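\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage{hyperref}

\title[Uniform log-Sobolev inequality for a planar Coulomb gas]{A uniform logarithmic Sobolev inequality for the planar Coulomb gas in the random matrix regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dC}{\mathbb{C}}\newcommand{\dE}{\mathbb{E}}\newcommand{\dR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
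\newcommand{\Ent}{\mathrm{Ent}}\newcommand{\Var}{\mathrm{Var}}\newcommand{\KL}{\mathrm{KL}}
\newcommand{\IND}{\mathbf{1}}\newcommand{\dd}{\mathrm{d}}\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}\newcommand{\na}{\nabla}\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}\newcommand{\veps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Bolley, Chafaï and Fontbona proved a Poincaré inequality for the planar Coulomb gas with quadratic confinement. They asked how the constant depends on the number of particles, and whether a logarithmic Sobolev inequality holds. We prove both inequalities with a constant independent of the number of particles, for the complex Ginibre ensemble and at every higher temperature of the random matrix regime. The test functions need not be symmetric, and the order of the constant is optimal. We also prove the quadratic transport inequality for exchangeable laws, with the sharp Gaussian constant.
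\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction and statement of the results}

\subsection{The model and earlier results}

We consider $N\geq2$ particles in $\dR^2\equiv\dC$, with configuration space and energy
\[
D:=\{x\in\dC^N:x_i\neq x_j\text{ for }i\neq j\},\qquad
H(x):=\frac1N\sum_{i=1}^N|x_i|^2+\frac1{2N^2}\sum_{i\neq j}\log\frac1{|x_i-x_j|^2}.
\]
The Coulomb gas at inverse temperature $\beta_N>0$ is the probability measure $P^N$ with density proportional to $\e^{-\beta_NH}$. For any speed $\alpha_N>0$, it is reversible for the diffusion
\begin{equation}\label{eq:SDE}
\dd X_t=\sqrt{2\alpha_N/\beta_N}\,\dd B_t-\alpha_N\na H(X_t)\,\dd t .
\end{equation}
In the \emph{crossover regime} $\beta_N$ is proportional to $N$. In the \emph{random matrix regime} $\beta_N=aN^2$ with $a>0$ fixed, and $a=1$ gives the complex Ginibre ensemble.

Let $\cF$ be the space of smooth real functions with compact support in $D$. Bolley, Chafaï and Fontbona \cite[Th.~1.3]{BCF} proved that, for each $N$ and $\beta_N$, the measure $P^N$ satisfies a Poincaré inequality on $\cF$ with some finite constant. They raised the questions of uniformity in $N$ and of a logarithmic Sobolev inequality.

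In the crossover regime, Rosenzweig \cite{Ros} answered both by proving a uniform logarithmic Sobolev inequality. Becker and Menegaki \cite{BM} had obtained a uniform Poincaré inequality at weak coupling; see also \cite{GLNW} for the torus. In the random matrix regime, Chafaï \cite{Cha} and Suzuki \cite{Suz} found the sharp Poincaré inequality for \emph{symmetric} functions of the Ginibre ensemble. The underlying $\db$ argument works for $a\leq1$, see Rosenzweig \cite{Ros} and Boursier and Leblé \cite{BL}. For general functions, \cite{Cha,Suz} record the lower bound given by the test function $\Re x_1$. To our knowledge no matching upper bound was known, even for the Poincaré constant at $a=1$.

\subsection{Uniform functional inequalities and long-time behavior}

We write $\Ent(g):=\dE(g\log g)-\dE g\log\dE g$. Our main result is the following.

\begin{theorem}[Uniform logarithmic Sobolev inequality]\label{th:LSI}
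For every $a\in(0,1]$ there is $C_a<\infty$ such that, for all $N\geq2$, for $\beta_N=aN^2$, and for all $f\in\cF$,
\[
\Ent_{P^N}(f^2)\leq2C_a\,\dE_{P^N}|\na f|^2
\quad\text{and}\quad
\Var_{P^N}(f)\leq C_a\,\dE_{P^N}|\na f|^2 .
\]
\end{theorem}

Theorem \ref{th:LSI} is proved in Sections \ref{se:sym} and \ref{se:LSI}. The order in $N$ is optimal in both inequalities. Indeed the first implies the second, and by \cite[Th.~1.2]{BCF},
\[
\Var_{P^N}(\Re x_1)=\frac12\Big(\frac12+\frac N{\beta_N}-\frac1{2N}\Big)\geq\frac14 .
\]
In particular the spectral gap of \eqref{eq:SDE} on the whole of $L^2(P^N)$ has exact order $\alpha_N/N^2$. If $P^N_t$ is the law of $X_t$ and $\KL$ is the relative entropy, the usual argument \cite[Ch.~5]{BGL} gives, for any initial law,
\[
\KL(P^N_t\|P^N)\leq\exp\Big(-\frac{2\alpha_Nt}{C_a\beta_N}\Big)\KL(P^N_0\|P^N).
\]

\subsection{Transport inequality}

One ingredient of the proof is of independent interest. Let $W_2$ be the quadratic Wasserstein distance on the Euclidean space $\dC^N$.

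\begin{theorem}[Sharp Talagrand inequality]\label{th:T2}
If $0<\beta_N\leq N^2$, then every exchangeable probability measure $Q$ on $\dC^N$ satisfies
\[
W_2(Q,P^N)^2\leq\frac N{\beta_N}\,\KL(Q\|P^N).
\]
Equality holds when $Q$ is obtained from $P^N$ by translating all particles by the same vector.
\end{theorem}

Theorem \ref{th:T2} is proved in Section \ref{se:T2}. The constant is that of the Gaussian measure obtained by removing the interaction. The linearization of this inequality is the sharp symmetric Poincaré inequality of \cite{Cha,Suz}. It implies Gaussian concentration for symmetric Lipschitz functions; see \cite{BL} for related concentration estimates.

\subsection{Comments and open problems}

\subsubsection{Strategy}
As in \cite{Ros}, we separate the unordered configuration from the labels, treat the labels by transpositions, and tighten a defective inequality with the Rothaus lemma. The argument of \cite{Ros} uses that the total charge $\beta_N/N$ felt by one particle is bounded. Here it is of order $N$, and a frozen configuration may contain very high barriers.

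We therefore exchange only nearby particles, and show that in a typical configuration such exchanges mix the labels as fast as on a square grid. This gives the Poincaré inequality. Entropy is also sensitive to rare configurations. The main work is to show that a large electric field, on the whole droplet or on a small disc, has a cost in Dirichlet energy.

\subsubsection{Inverse temperature}
The essential use of $a\leq1$ is in Lemma \ref{le:dbar}. Some restriction is needed in Theorem \ref{th:T2}. For $N=2$, $w=x_1-x_2$ and $s=\sqrt{a^2+4}-a$, the eigenfunction $|w|^s\cos(2\arg w)$ violates its linearization as soon as $a>3/2$. We do not know whether Theorem \ref{th:LSI} holds for $a>1$. We do not control $C_a$ as $a\to0$, so the range $N\ll\beta_N\ll N^2$ is not covered either.

\subsubsection{Symmetric functions}
On symmetric functions one expects a logarithmic Sobolev constant of order $1/N$. Theorem \ref{th:T2} supports this, but we do not prove it.

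\subsubsection{Tagged particle}
In microscopic units, Theorem \ref{th:LSI} says that the labels mix in a droplet of radius $\sqrt N$ within the diffusive time $N$. This is in apparent tension with the sub-diffusivity asserted by Osada \cite{Osa} for the infinite Ginibre dynamics. We work only with finite systems and do not study the passage to that limit.

\section{Useful formulas}\label{se:formulas}

From now on $a:=\beta_N/N^2\in(0,1]$ and $M:=aN$. The positive constants $c,C$, and those implicit in $\asymp$, depend only on $a$ unless indicated otherwise.

\medskip\noindent{\bf Microscopic scale.}
The dilation $z=\sqrt M\,x$ maps $P^N$ to
\[
\mu(\dd z):=Z^{-1}\e^{-U(z)}\dd z,\qquad U(z):=\sum_i|z_i|^2-2a\sum_{i<j}\log|z_i-z_j| .
\]
The symbols $\dE$, $\Var$, $\Ent$ refer to $\mu$, and $x,y$ now denote points of the plane. With $\cI(f):=\dE|\na f|^2$, Theorem \ref{th:LSI} amounts to
\begin{equation}\label{eq:goal}
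\Ent(f^2)\leq CN\,\cI(f),\qquad f\in\cF.
\end{equation}

Let $\cH$ be the completion of $\cF$ for $\|f\|_\cH^2:=\dE f^2+\cI(f)$. It contains every locally Lipschitz function on $D$ of finite norm, since a cutoff at distance $\delta$ from the collisions has energy $O(\delta^{2a})$. For a function $\Theta\geq0$ on $D$ and a number $A>0$, we write
\[
\Theta\preceq A\quad\text{when}\quad
\langle\Theta\rangle:=\dE(\Theta f^2)\leq CA\,\|f\|_\cH^2\quad\text{for all }f\in\cF .
\]
By Fatou's lemma the bound then holds for all $f\in\cH$. In particular $\dE\Theta\leq CA$.

\medskip\noindent{\bf Forces.}
With the usual complex derivatives $\pd,\db$, let
\[
F_i:=\pd_{z_i}U=\bar z_i-a\sum_{j\neq i}\frac1{z_i-z_j}.
\]
Then $|\na_iU|=2|F_i|$ and $\Delta_iU=4$ on $D$. For $f\in\cF$ and $g:=f\e^{-U/2}/\sqrt Z$, an integration by parts in $z_i$ alone gives
\begin{equation}\label{eq:gs}
\int\big(|\na_ig|^2+|F_i|^2g^2\big)\dd z_i=\int\big(|\na_if|^2+2f^2\big)\frac{\e^{-U}}Z\,\dd z_i .
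\end{equation}

\medskip\noindent{\bf Smeared field.}
Fix a smooth radial probability density $\kappa$, supported in the closed unit disc and positive in the open one. Let $\log_\kappa:=\kappa*\log|\cdot|$ and
\[
u(x):=|x|^2-2a\sum_j\log_\kappa(x-z_j),\qquad F:=\pd u,\qquad\rho:=\pi a\sum_j\kappa(\cdot-z_j),
\]
so that $\db F=1-\rho$. Let $n(x):=\#\{j:|z_j-x|\leq2\}$ and $n_i:=n(z_i)\geq1$. Let $n_Q$ be the number of particles in a square $Q$ of the unit lattice. For fixed $p\geq1$,
\[
\int\rho^p\asymp\int n^p\asymp\sum_Qn_Q^p\asymp\sum_in_i^{p-1}.
\]

By Newton's theorem, $\ell:=\log_\kappa-\log|\cdot|$ is nonnegative and vanishes outside the unit disc. Moreover $|\na\ell(x)|\leq1/|x|$ and $|\ell(x)-\log_+(1/|x|)|\leq C$. We have $F_i-F(z_i)=2a\sum_{j\neq i}\pd\ell(z_i-z_j)$. We multiply by $\kappa(z_i-x)$, sum over $i$, and symmetrize using that $\pd\ell$ is odd. This gives
\begin{equation}\label{eq:ward}
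\Big|\rho(x)F(x)-\pi a\sum_i\kappa(z_i-x)F_i\Big|\leq Cn(x)^2+Cn(x)F^\sharp(x),
\end{equation}
where $F^\sharp(x)$ is the oscillation of $F$ on $B(x,2)$. The Cauchy\,--\,Pompeiu formula and the Poincaré inequality on a disc give
\begin{equation}\label{eq:osc}
F^\sharp(x)\leq C\big(1+\|\na F\|_{L^2(B(x,3))}+\|n\|_{L^2(B(x,5))}\big).
\end{equation}

\medskip\noindent{\bf Electric energy.}
The droplet is $\Sigma:=B(0,\sqrt M)$. Set $d(x):=(|x|-\sqrt M)_+$ and $u_\infty:=|\cdot|^2-\frac2\pi\log|\cdot|*\IND_\Sigma$. Then $F_\infty:=\pd u_\infty=(\bar x-M/x)\IND_{\Sigma^c}$ satisfies $|F_\infty|\leq2d$. The function $\zeta:=u_\infty-u_\infty(0)$ is convex, and $d^2\leq\zeta\leq2d^2$. The excess field $\xi:=F-F_\infty$ is Lipschitz, is holomorphic and $O(|x|^{-2})$ near infinity, and satisfies $\db\xi=\IND_\Sigma-\rho$. Its energy is
\begin{equation}\label{eq:energy}
\cE:=\int|\xi|^2=-\frac2\pi\iint\log\frac{|x-y|}{\sqrt N}\,\db\xi(x)\,\db\xi(y)\,\dd x\,\dd y .
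\end{equation}
Expanding the double integral gives the classical splitting formula (see \cite{Ser})
\begin{equation}\label{eq:split}
U=U_N+\frac1{\pi a}\int\zeta\rho+\frac{\cE}{2\pi a}+a\sum_{i\neq j}\ell_2(z_i-z_j).
\end{equation}
Here $U_N$ is a constant, and $\ell_2:=\kappa*\log_\kappa-\log|\cdot|$ satisfies $0\leq\ell_2\leq\log_+(2/|\cdot|)$.

\section{Proof of Theorem \ref{th:T2}}\label{se:T2}

We use Hörmander's theorem \cite[Th.~2.2.1$'$]{Hor} in the following form. Let $\Omega$ be a pseudoconvex open set and let $\varphi-s|z|^2$ be plurisubharmonic on $\Omega$, with $s>0$. Let $f,\db f\in L^2(\Omega,\e^{-\varphi})$, and let $h$ be the orthogonal projection of $f$ on the holomorphic functions. Then $s\int|f-h|^2\e^{-\varphi}\leq\int|\db f|^2\e^{-\varphi}$.

The next lemma is the argument of \cite{Cha,Suz,Ros} with an additional weight.

\begin{lemma}[Holomorphic approximation]\label{le:dbar}
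Let $p\geq1$ and $0\leq t<1$. Let $\psi:(\dC^N)^p\to\dR$ be invariant under the group $\mathfrak S_N^p$ of permutations within each factor, with $|z|^2-\psi$ convex. Let $\mu_t$ be the probability measure proportional to $\e^{t\psi}\mu^{\otimes p}$. Let $f$ be real, locally Lipschitz and $\mathfrak S_N^p$-invariant, with $f,\na f\in L^2(\mu_t)$. Then the projection $h$ of $f$ on the holomorphic functions in $L^2(D^p,\mu_t)$ is entire, and
\[
\int|f-h|^2\dd\mu_t\leq\frac1{4(1-t)}\int|\na f|^2\dd\mu_t .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:dbar}]
The set $D^p$ is the complement of a complex hypersurface, hence pseudoconvex. On it the potential of $\mu_t$ is the sum of $(1-t)|z|^2$, of the convex function $t(|z|^2-\psi)$, and of a pluriharmonic function. Since $|\db f|=|\na f|/2$, Hörmander's theorem gives the inequality.

The function $h$ is $\mathfrak S_N^p$-invariant. Near a point lying on exactly one collision hyperplane, its Laurent series in the corresponding variable $w=z_i-z_j$ therefore has only even powers. The density of $\mu_t$ is comparable to $|w|^{2a}$ there. Since $a\leq1$, square integrability excludes $w^k$ for $k\leq-2$. Thus $h$ extends holomorphically outside an analytic set of codimension two, hence everywhere.
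\end{proof}

We recall how the symmetric Poincaré inequality of \cite{Cha,Suz,Ros} follows. Take $p=1$, $t=0$ and $\dE f=0$. By rotation invariance $h(0)=\dE h=0$ and $\dE h^2=0$, so $h\perp\bar h$. As $f$ is real, Bessel's inequality gives $\dE f^2\geq2\dE|h|^2$, that is $\dE f^2\leq2\dE|f-h|^2$. Hence
\begin{equation}\label{eq:PIsym}
\Var(f)\leq\tfrac12\,\cI(f)\quad\text{for symmetric }f\in\cH .
\end{equation}

The following proof combines Gozlan's use of the empirical measure of independent copies \cite{Goz} with a known consequence of circular symmetry: it turns Hörmander's estimate into a variance bound \cite{Ber,CE}.

\begin{proof}[Proof of Theorem \ref{th:T2}]
We must show that $W_2(\nu,\mu)^2\leq\KL(\nu\|\mu)$ for exchangeable $\nu$. For $z=(z^1,\ldots,z^p)\in(\dC^N)^p$ set
\[
\psi(z):=p\,W_2\Big(\frac1{p\,N!}\sum_{k,\sigma}\delta_{\sigma z^k},\,\mu\Big)^2
=\inf\frac1{N!}\sum_{k,\sigma}\int|\sigma z^k-w|^2\,\pi_{k,\sigma}(\dd w).
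\]
Here $\sigma\in\mathfrak S_N$ permutes the coordinates, and the infimum is over families of probability measures $\pi_{k,\sigma}$ with average $\mu$. Thus $\psi-|z|^2$ is concave, being an infimum of affine functions. Also $\sqrt\psi$ is $1$-Lipschitz, so $|\na\psi|^2\leq4\psi$. Finally $\psi$ is invariant under $\mathfrak S_N^p$ and under $z\mapsto\e^{\ii\theta}z$.

Apply Lemma \ref{le:dbar} with $f=\psi$. The projection $h$ is entire and rotation invariant, hence constant. The function $\Lambda(t):=\log\int\e^{t\psi}\dd\mu^{\otimes p}$ therefore satisfies
\[
\Lambda''(t)=\Var_{\mu_t}(\psi)\leq\frac{\Lambda'(t)}{1-t},
\quad\text{whence}\quad
\Lambda(t)\leq\Lambda'(0)\log\frac1{1-t},\qquad0\leq t<1 .
\]
By the law of large numbers in $W_2$, we have $\Lambda'(0)=o(p)$ as $p\to\infty$. The convexity of $W_2(\cdot,\mu)^2$, the exchangeability of $\nu$ and the entropy inequality give
\[
tp\,W_2(\nu,\mu)^2\leq t\int\psi\,\dd\nu^{\otimes p}\leq p\,\KL(\nu\|\mu)+\Lambda(t).
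\]
Divide by $p$, then let $p\to\infty$ and $t\to1$. If $\nu$ is the translate of $\mu$ by $(w,\ldots,w)$, both sides of the resulting inequality equal $N|w|^2$.
\end{proof}

\section{Proof of Theorem \ref{th:LSI} for symmetric functions}\label{se:sym}

Call a bounded continuous function $\omega:\dC\times\dC^N\to(0,\infty)$ a \emph{$\Gamma$-weight} if $\omega(x',z')\leq\Gamma\omega(x,z)$ whenever $|x-x'|\leq1$ and $z,z'$ differ in at most one coordinate. We write $\omega_i:=\omega(z_i,z)$. The argument on circles below is modelled on the magnetic Hardy inequality of Laptev and Weidl \cite{LW}.

\begin{lemma}[Cost of forces and of crowding]\label{le:weight}
For every $\Gamma$-weight and every $f\in\cH$, with $g=f\e^{-U/2}/\sqrt Z$,
\[
\sum_i\int\omega_i\big(|\na_ig|^2+(|F_i|^2+n_i)g^2\big)\dd z\leq C_\Gamma\sum_i\dE\big[\omega_i(|\na_if|^2+f^2)\big].
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:weight}]
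We may assume $f\in\cF$. For a unit lattice square $Q$ with center $x_Q$, let $3Q$ and $5Q$ be its concentric dilates. Apply \eqref{eq:gs} to $f\chi(z_i)$, where the cutoff $\chi$ equals $1$ on $3Q$ and is supported in $5Q$. Up to a factor $\Gamma$, the number $\omega(x_Q,z)$ does not depend on $z_i$, and it is comparable to $\omega_i$ when $z_i\in5Q$. Summing over $Q$ and $i$ gives
\begin{equation}\label{eq:loc}
\sum_{Q,i}\int_{z_i\in3Q}\omega(x_Q,z)\big(|\na_ig|^2+|F_i|^2g^2\big)\dd z\leq C_\Gamma\sum_i\dE\big[\omega_i(|\na_if|^2+f^2)\big].
\end{equation}
It remains to treat $\sum_i\omega_in_i$, which is at most $C_\Gamma\sum_Q\omega(x_Q,z)n_Q^2$.

Freeze all particles but $z_i$, and suppose that $m\geq m_0$ of them lie in $Q$, with $m_0=m_0(a)$ large. Cut $Q$ into subsquares of side $s:=1/\lfloor\sqrt m/2\rfloor$. Let $x$ be the center of a subsquare containing a frozen particle. For almost every $t\in[s,2s]$, the flux of $\na_iU$ through the circle $|z_i-x|=t$ is at most $4\pi t^2-4\pi a\leq-2\pi a$. Hence $\oint|F_i|^2\geq c/s$ on this circle. Moreover $\max g^2\leq2\min g^2+Cs\oint|\na_ig|^2$ there, so
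\[
s^{-2}\oint g^2\leq C\oint\big(|\na_ig|^2+|F_i|^2g^2\big).
\]
After integration in $t$, the Poincaré inequality on $B(x,2s)$ gives the same bound with integrals over this disc. These discs lie in $3Q$ and have bounded overlap. If $Q'$ is the union of the subsquares containing a frozen particle, we get
\[
m\int_{Q'}g^2\,\dd z_i\leq C\int_{3Q}\big(|\na_ig|^2+|F_i|^2g^2\big)\dd z_i .
\]
In a configuration with $n_Q=m+1$, all particles of $Q$ use the same subdivision, and at most $m/4$ of them are alone in their subsquare. Thus the left-hand side of \eqref{eq:loc} controls $\sum_Q\omega(x_Q,z)n_Q^2\IND_{n_Q>m_0}$, integrated against $g^2$. The other squares contribute at most $C_\Gamma\sum_i\omega_i$.
\end{proof}

Let $J:=\sum_i(|F_i|^2+n_i)\geq N$ and $r_{\max}:=\max_i|z_i|$. Define
\[
\cK:=\int(\rho+\rho^2)|F|^2,\qquad\cA:=\{r_{\max}+\|\rho\|_2\leq K\sqrt N\}.
\]

\begin{lemma}[A priori bounds]\label{le:apriori}
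If $K=K(a)$ is large enough, then $J\IND_{\cA^c}\preceq1$ and
\[
J+\sum_{i\neq j}\ell_2(z_i-z_j)+\IND_\cA\Big(\cK+\int n^4\Big)\preceq N .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:apriori}]
Let $m_k:=N^{-1}\sum_i|z_i|^k$. We symmetrize the sum $\sum_iz_i|z_i|^kF_i$ and use $\big|x|x|^k-y|y|^k\big|\leq|x-y|\sum_{l=0}^k|x|^l|y|^{k-l}$. This gives
\[
m_{k+2}\leq\sqrt J\,m_{k+1}+N\sum_{l=0}^km_lm_{k-l}.
\]
As $m_0=1$ and $m_1^2\leq m_2$, we have $m_1\leq2\sqrt J$. By induction $m_k/(2\sqrt J)^k$ is at most the $k$-th Motzkin number, hence at most $3^k$. Letting $k\to\infty$ yields
\begin{equation}\label{eq:rmax}
r_{\max}\leq6\sqrt J .
\end{equation}
Thus $\Xi:=(r_{\max}+\|\rho\|_2)/\sqrt N$ satisfies $N\Xi^2\leq CJ$. Also $|\na\Xi|\leq C$, because $\big|\na\|\rho\|_2\big|^2\leq C\sum n_i^2/\sum n_i\leq CN$. Apply Lemma \ref{le:weight} with $\omega=1$ to $\chi f$, where $\chi:=\min(1,(\Xi-K+1)_+)$. We get $\langle J\chi^2\rangle\leq C\|f\|_\cH^2+CN\langle\chi^2\rangle$. For $K$ large the last term is absorbed on the left, which proves the first claim.

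Let $q(x):=\sum_j\e^{-|x-z_j|}\leq N$. We have $n_i\leq Cq(z_i)$, and $\sum_iq(z_i)^k\leq C\int n^{k+1}$ for $k=1,2$. Lemma \ref{le:weight} with the weights $1$, $1+q$ and $1+\min(q^2,N)$ gives successively
\[
J\preceq N,\qquad\sum_in_i(|F_i|^2+n_i)\preceq N,\qquad\sum_in_i\min(n_i^2,N)\preceq N .
\]
On $\cA$ we have $n_i\leq C\sqrt N$, so $\IND_\cA\int n^4\preceq N$. The second weight also gives $\sum_i\int n_i|\na_ig|^2\leq CN\|f\|_\cH^2$. This bounds the sum of the $\ell_2$ terms, since by the Sobolev inequality
\[
\int\ell_2(z_i-z_j)g^2\,\dd z_i\leq C\int_{B(z_j,2)}(|\na_ig|^2+g^2)\,\dd z_i .
\]

The Calderón\,--\,Zygmund inequality gives $\|\na(F-\bar x)\|_4\leq C\|\rho\|_4$. As $n$ is integer valued, \eqref{eq:osc} and Hölder's inequality yield $\int(nF^\sharp)^2\leq C\int n^4$. Hence, by \eqref{eq:ward},
\[
\int\rho^2|F|^2\leq C\sum_in_i|F_i|^2+C\int n^4 .
\]
If $\rho(x)>0$, then $n(x)\geq1$ and $B(x,2)$ contains a disc of radius $1/2$ on which $\rho\geq c$. In that case $|F(x)|^2\leq C\int_{B(x,2)}\rho^2|F|^2+2n(x)^2F^\sharp(x)^2$. Since $\rho\leq\rho^2+\IND_{\rho>0}$, the last displayed bound also holds for $\cK$.
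\end{proof}

The next lemma is deterministic. It says that a charge density which feels almost no force is close to the uniform density on the droplet.

\begin{lemma}[Stability of the droplet]\label{le:stab}
On $\cA$ we have
\[
\cE\leq C\cK+C\int(\rho+\rho^2)d^2
\quad\text{and}\quad
\int\rho\,d^2\leq C\sqrt{\cE\cK}+C\cK .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:stab}]
Let $X:=\int_\Sigma|\xi|^2$ and $Y:=\cE-X$. Plancherel's theorem for $\xi^2$ gives $\|\xi\,\pd\xi\|_2=\|\xi\,\db\xi\|_2$. Integrating by parts,
\[
\int|\xi|^2\,\db\xi=-\frac12\int\xi^2\,\overline{\pd\xi}\leq\frac12\|\xi\|_2\|\xi\,\db\xi\|_2\leq\frac\cE8+\frac12\int|\xi|^2(\IND_\Sigma+\rho^2).
\]
The left-hand side is $X-\int\rho|\xi|^2$. Therefore
\begin{equation}\label{eq:X}
X\leq\frac\cE4+2\int(\rho+\rho^2)|\xi|^2 .
\end{equation}
Let $v:=u-u_\infty$, so that $|\na v|=2|\xi|$, and let $w(x):=v(x)-v(M/\bar x)$ on $\Sigma^c$. The function $w$ is bounded and vanishes on $\pd\Sigma$. By conformal invariance of the Dirichlet integral,
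\[
4\sqrt Y(\sqrt Y-\sqrt X)\leq\int_{\Sigma^c}\na v\cdot\na w=4\int_{\Sigma^c}\rho w\leq C\|\rho\,d\|_2(\sqrt X+\sqrt Y).
\]
The last step is Hardy's inequality along the rays of the annulus $\sqrt M<|x|<K\sqrt N+1$. Hence $\sqrt Y\leq\sqrt X+C\|\rho\,d\|_2$, and $\cE\leq3X+C\|\rho\,d\|_2^2$. With \eqref{eq:X} and $|\xi|\leq|F|+2d$, this proves the first inequality.

For the second, write $|x|^2-xF=\phi+\ii\tau$ with $\phi,\tau$ real, and use the coordinates $x=\e^{s+\ii\theta}$. The equation $\db F=1-\rho$ becomes
\[
\phi_s-\tau_\theta=h:=2|x|^2\rho,\qquad\tau_s+\phi_\theta=0 .
\]
In the next two displays, gradients and $L^2$ norms are taken on the cylinder of the $(s,\theta)$. The functions $\tau$, $\na\tau$ and $(\phi-M)_+$ decay exponentially at both ends. Testing $\tau_{ss}+\tau_{\theta\theta}=-h_\theta$ against $\tau^3$ and using $|\tau|\leq|x||F|$, we get
\[
\|\tau\na\tau\|\leq\|\tau h\|\leq CN\sqrt\cK .
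\]
Since $|x|^2-xF_\infty=\min(|x|^2,M)$, we have $(\phi-M)_+\leq|x||\xi|$, so that $\|(\phi-M)_+\|^2\leq\cE$. Thus
\begin{align*}
2\int(\phi-M)_+^2\,\rho\,\dd x&=\iint(\phi-M)_+^2(\phi_s-\tau_\theta)\,\dd s\,\dd\theta\\
&=-2\iint(\phi-M)_+\tau\tau_s\,\dd s\,\dd\theta\leq CN\sqrt{\cE\cK}.
\end{align*}
We conclude with $\sqrt M\,d\leq(|x|^2-M)_+\leq(\phi-M)_++|x||F|$.
\end{proof}

\begin{proposition}[Energy bound]\label{pr:energy}
We have $\cE+\int\rho\,d^2\preceq N$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pr:energy}]
In \eqref{eq:energy}, use $|\log t|\leq\log_+(1/t)+t$ and Young's inequality. With \eqref{eq:rmax}, this gives for every configuration
\[
\cE+\int\rho\,d^2\leq CN\|\db\xi\|_2^2+CN^2\Big(1+\frac{r_{\max}}{\sqrt N}\Big)+CN(1+r_{\max})^2\leq CNJ .
\]
By Lemma \ref{le:apriori}, the contribution of $\cA^c$ is therefore $\preceq N$. Let $f\in\cF$ with $\|f\|_\cH=1$. Lemma \ref{le:weight} with the weight $1+\min(d^2,N)$ gives $\langle\IND_\cA\int\rho^2d^2\rangle\leq CN+C\langle\int\rho\,d^2\rangle$. Lemmas \ref{le:apriori} and \ref{le:stab} now yield
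\[
\langle\cE\rangle\leq CN+C\Big\langle\int\rho\,d^2\Big\rangle,\qquad
\Big\langle\int\rho\,d^2\Big\rangle\leq CN+C\sqrt{N\langle\cE\rangle}.
\]
Both quantities are finite, so both are at most $CN$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for symmetric $f\in\cH$]
First let $f\in\cF$ be symmetric with $\dE f^2=1$. Let $g$ be as in \eqref{eq:gs} and $\nu:=g^2\dd z$. By \eqref{eq:split} and the convexity of $\zeta$, we have $U\geq U_N+\sum_i\zeta(z_i)$. Hence $\log Z\leq-U_N+N\log(CN)$. By \eqref{eq:split}, Lemma \ref{le:apriori} and Proposition \ref{pr:energy},
\[
\Ent(f^2)=\int g^2\log g^2+\langle U\rangle+\log Z\leq\int g^2\log g^2+N\log N+CN\|f\|_\cH^2 .
\]
Tile $\dC^N$ by the cubes $\mathbf Q=Q_1\times\cdots\times Q_N$. By tensorization, the uniform measure on a unit cube satisfies a logarithmic Sobolev inequality with a universal constant. By symmetry, $\nu(\mathbf Q)\leq\prod_Qn_Q!/N!$, where the $n_Q$ are the occupation numbers of $\mathbf Q$. Therefore
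\[
\int g^2\log g^2\leq C\int|\na g|^2+\sum_{\mathbf Q}\nu(\mathbf Q)\log\nu(\mathbf Q)\leq C\int|\na g|^2+C\langle J\rangle-\log N! .
\]
Lemma \ref{le:weight} and Stirling's formula give $\Ent(f^2)\leq CN\|f\|_\cH^2$. By homogeneity and density, this holds for all symmetric $f\in\cH$. We conclude with \eqref{eq:PIsym} and the Rothaus lemma $\Ent(f^2)\leq\Ent((f-\dE f)^2)+2\Var(f)$, see \cite[Lem.~5.1.4]{BGL}.
\end{proof}

\section{Proof of Theorem \ref{th:LSI}}\label{se:LSI}

Until the last paragraph of this section we assume $N\geq N_0(a)$, with $N_0(a)$ large. We set $L:=\log N$.

The \emph{bulk} is the disc $\Sigma_0:=B(0,\sqrt M-N^{0.46})$. Fix a homeomorphism, bi-Lipschitz with constant $C$, from a square whose side is a power of two in $(\sqrt N/2,\sqrt N]$ onto $\Sigma_0$. The images of the dyadic subsquares of side $l$ are called \emph{blocks of side $l$}. The blocks of side $1$ are the \emph{cells}, and the images of their centers are the \emph{sites}. Sites inherit the neighbor relation $\sim$ of the square grid.

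\subsection{Screening in the bulk}

Fix a small universal constant $\veps>0$. Let $S(y,r):=\int_{B(y,r)}|F|$. We say that $B(y,r)$ is \emph{screened} if $S(y,r)\leq\veps r^3$.

\begin{lemma}[Improvement of screening]\label{le:improve}
For every $\Lambda>0$ there is $r_0=r_0(a,\Lambda)$ with the following property. If $r\geq r_0$, if $B(y,2r)$ is screened, and if
\[
J(y,r):=\sum_{z_i\in B(y,3r)}(|F_i|^2+n_i)\leq\Lambda r^2,
\]
then $S(y,r)\leq\veps r^3/2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:improve}]
Take a sequence of counterexamples with $r\to\infty$, in which $N$ and $y$ may vary. Set $\tilde F(x):=F(y+rx)/r$ and $\tilde\rho(x):=\rho(y+rx)$. On $B(0,2)$ we have $\|\tilde F\|_1\leq8\veps$, and $\db\tilde F=1-\tilde\rho$ is bounded in $L^2$. So $\tilde F$ is bounded in $H^1_{\mathrm{loc}}(B(0,2))$. Along a subsequence, $\tilde F\to\Phi\in H^1_{\mathrm{loc}}$ strongly in $L^2_{\mathrm{loc}}$, and $\tilde\rho\to\rho_*$ weakly in $L^2$.

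By \eqref{eq:ward} and \eqref{eq:osc}, $\int_{B(y,tr)}\rho|F|=O(r^2)$ for each $t<2$. This means that $\int_{B(0,t)}\tilde\rho|\tilde F|=O(1/r)$, hence $\rho_*\Phi=0$. As $\na\Phi=0$ almost everywhere on $\{\Phi=0\}$, we get
\[
\db\Phi=\IND_{\{\Phi\neq0\}}.
\]
In particular $\Phi$ is continuous. The Cauchy\,--\,Pompeiu formula on discs of radius $\veps^{1/3}$ gives $|\Phi|\leq C\veps^{1/3}\leq1/2$ on $B(0,3/2)$, with $C$ universal.

We finish with the nondegeneracy argument of the obstacle problem \cite{Caf}. Suppose that $\Phi(x_0)\neq0$ with $|x_0|<1$. On the open set $\{\Phi\neq0\}\cap B(x_0,1/2)$, the function $\Phi$ is harmonic and $\pd\db|\Phi|^2\geq|\db\Phi|^2=1$. So $|\Phi|^2-|x-x_0|^2$ is subharmonic there. It is nonpositive on the boundary and positive at $x_0$, which is impossible. Hence $\Phi=0$ on $B(0,1)$, and $S(y,r)/r^3\to0$, a contradiction.
\end{proof}

Let $r_1$ be the power of two in $[N^{0.45},2N^{0.45})$. Let $\mathcal N_r$ be the number of sites $y$ such that $B(y,r)$ is not screened.

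\begin{proposition}[Unscreened discs are rare]\label{pr:screen}
For every $A\geq1$ there is $r_0$ such that $\mathcal N_r\preceq N\e^{-Ar^2}+N^{0.15}$ for all powers of two $r\in[r_0,r_1]$. The constants depend only on $a$ and $A$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pr:screen}]
Let $\|f\|_\cH=1$. For a site $y$ set
\[
W:=\min\Big\{1,\exp\Big(\frac{2A}{\veps r}\big(S(y,r)-\veps r^3\big)\Big)\Big\},\qquad\eta_i:=\e^{-|z_i-y|/r}.
\]
Moving one particle changes $S(y,r)$ by at most $4\pi r$. Hence $W\e^{-|x-y|/r}$ is a $\Gamma$-weight, with $\Gamma$ depending only on $A$. For any $k\geq1$ we have $\sum_i\eta_i\leq k^{-1}\sum_i\eta_in_i+Ckr^2$. With $k$ large, Lemma \ref{le:weight} gives
\[
\langle WJ(y,r)\rangle\leq C_A\Big(\sum_i\dE\big[\eta_i|\na_if|^2\big]+r^2\langle W\rangle\Big).
\]
Take $\Lambda=100C_A$ in Lemma \ref{le:improve}. For $r\geq r_0$ that lemma gives, pointwise,
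\[
\IND_{B(y,r)\text{ not screened}}\leq W\leq\e^{-Ar^2}+\IND_{B(y,2r)\text{ not screened}}+\frac{WJ(y,r)}{\Lambda r^2}.
\]
We integrate, absorb $\langle W\rangle/100$, and sum over the sites using $\sum_y\eta_i\leq Cr^2$. This yields
\[
\langle\mathcal N_r\rangle\leq1.02\,\langle\mathcal N_{2r}\rangle+CN\e^{-Ar^2}+C .
\]
At the top scale $B(y,r_1)\subset\Sigma$, where $F=\xi$. If this disc is not screened, then $\int_{B(y,r_1)}|\xi|^2\geq cr_1^4$. Hence $\mathcal N_{r_1}\leq C\cE/r_1^2\preceq N^{0.1}$ by Proposition \ref{pr:energy}. Since $1.02^{\log_2N}\leq N^{0.05}$, the result follows by iteration.
\end{proof}

\subsection{Exchanging two particles}

Let $\tau_{ij}z$ be $z$ with the coordinates $i\neq j$ exchanged. Write $z_i=m+h$ and $z_j=m-h$. For $\gamma\in\dC$, let $z^\gamma$ be obtained by moving these two particles to $w_\pm:=m\pm\gamma h$. We go from $\tau_{ij}z$ to $z$ along the paths
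\[
\gamma_\lambda(t):=t+\ii\lambda(1-|t|),\qquad t\in[-1,1],\quad\lambda\in(0,1].
\]
Note that $\lambda/2\leq|\gamma_\lambda|\leq1$. The \emph{barrier} of the path is $\sup_tU(z^{\gamma_\lambda(t)})-U(z)$. Let $b_{ij}(z)$ be the infimum of the integers $b\geq1$ such that
\begin{enumerate}
\item $|z_i-z_j|\leq b$, and $B(m,2|z_i-z_j|)$ contains at most $\e^b$ particles;
\item the set of $\lambda\in[\e^{-b},1]$ with barrier at most $b$ has measure at least $\e^{-b}$.
\end{enumerate}
We also set $b_{ii}:=0$.

\begin{lemma}[Cost of exchanges]\label{le:exch}
For every $f\in\cF$,
\[
\sum_{i<j}\dE\big[\e^{-6b_{ij}}(f-f\circ\tau_{ij})^2\big]\leq C\,\cI(f).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:exch}]
On $\{b_{ij}=b\}$, for each $\lambda$,
\[
(f-f\circ\tau_{ij})^2(z)\leq Cb^2\int_{-1}^1\big(|\na_if|^2+|\na_jf|^2\big)(z^{\gamma_\lambda(t)})\,\dd t .
\]
Averaging over the set of $\lambda$ in (2) costs a factor $\e^b$. For fixed $\lambda$ and $t$, change variables to $z'=z^{\gamma_\lambda(t)}$. The Jacobian costs $|\gamma_\lambda(t)|^{-2}\leq4\e^{2b}$, and the ratio of densities costs $\e^b$.

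Given $z'$ and $i$, at most $\e^b$ indices $j$ contribute. Indeed, choose among them one with $|z'_j-z'_i|$ maximal. In the corresponding configuration $z$, all the others lie in $B(m,2|z_i-z_j|)$, and (1) applies. Thus the pairs with $b_{ij}=b$ contribute at most $Cb^2\e^{-b}\cI(f)$ to the sum.
\end{proof}

To estimate barriers, note that the points $w_\pm$ travel on a rhombus with opposite vertices $z_i,z_j$. For $k\neq i,j$, let $s_k(\lambda)\leq1$ be the distance from $z_k$ to this curve, divided by $\min(|z_i-z_k|,|z_j-z_k|)$. Each side lies on a line through $z_i$ or $z_j$ making an angle $\pm\arctan\lambda$ with $h$. Therefore
\begin{equation}\label{eq:angle}
|\{\lambda\in(0,1]:s_k(\lambda)\leq s\}|\leq Cs,\qquad s>0 .
\end{equation}
Since $\max_\pm|w_\pm-z_k|\geq\max(|z_k-m|,|\gamma h|)$, we have along the whole path
\begin{equation}\label{eq:minmax}
\min_\pm|w_\pm-z_k|\geq s_k\min_{l\in\{i,j\}}|z_l-z_k|,\qquad
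\max_\pm|w_\pm-z_k|\geq\frac\lambda4\max_{l\in\{i,j\}}|z_l-z_k| .
\end{equation}

\begin{lemma}[Barriers in a screened disc]\label{le:barrier}
If $r\geq40$ and $B(y,r)$ is screened, then $B(y,r/20)$ contains a particle, and $b_{ij}\leq Cr^2$ whenever $z_i,z_j\in B(y,r/10)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:barrier}]
Test $\db F=1-\rho$ against bump functions at scale $r$. This shows that the set $I$ of particles in $B(y,r/2)$ has at most $Cr^2$ elements. As $\veps$ is small, it also shows that $\rho$ does not vanish identically on $B(y,r/40)$, whence the first claim.

The function $\varphi(x):=2\Re(\bar yx)-2a\sum_{k\notin I}\log|x-z_k|$ is harmonic in $B(y,r/2)$. On $B(y,r/2-1)$ we have
\[
\pd\varphi=F-(\bar x-\bar y)+2a\sum_{k\in I}\pd\log_\kappa(x-z_k),
\]
whose $L^1$ norm on this disc is at most $Cr^3$. Hence $|\na\varphi|\leq Cr$ on $B(y,r/5)$, which contains the rhombus. By \eqref{eq:minmax}, for $\lambda\in[1/2,1]$ the barrier is at most
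\[
Cr^2+2\sum_{k\in I\setminus\{i,j\}}\log\frac1{s_k(\lambda)} .
\]
By \eqref{eq:angle} its integral in $\lambda$ is at most $Cr^2$. Markov's inequality gives (2), and the bound on $I$ gives (1).
\end{proof}

\subsection{Typical configurations}

Near the edge of the droplet we need estimates only under $\mu$.

\begin{proposition}[Exchanges up to the edge]\label{pr:typical}
There are a deterministic disc $\Sigma_1\supset\Sigma_0$ of radius at most $C\sqrt N$ and an event $\cG$ with $\mu(\cG^c)\leq1/N$ such that, on $\cG$:
\begin{itemize}
\item[(i)] all particles lie in $\Sigma_1$, and $n\leq CL^{0.6}$ everywhere;
\item[(ii)] every point of $\Sigma_1$ is within distance $4L^{0.7}$ of a particle;
\item[(iii)] $b_{ij}\leq CL^{0.7}$ whenever $|z_i-z_j|\leq10L^{0.7}$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pr:typical}]
Apply Lemma \ref{le:weight} with $f=1$ and the weight $\e^{-|\cdot-x|}$, and absorb the right-hand side as in the proof of Proposition \ref{pr:screen}. This gives
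\begin{equation}\label{eq:n2}
\sup_x\dE\,n(x)^2\leq C .
\end{equation}
Set $u_0:=\dE u$, $\rho_0:=\dE\rho\leq C$ and $\tilde u:=u-u_0$.

\emph{Step 1: fluctuations of the potential.} Let $|x-x'|\leq2L$. Then $\tilde u(x)-\tilde u(x')=X-\dE X$, where $X=\sum_j\phi(z_j)$ and $\phi:=2a\log_\kappa(x'-\cdot)-2a\log_\kappa(x-\cdot)$. Theorem \ref{th:T2}, applied to the law proportional to $\e^{tX}\mu$, gives
\begin{equation}\label{eq:dual}
\log\dE\,\e^{t(X-\dE X)}\leq\dE\sum_j\sup_w\big\{t\phi(w)-t\phi(z_j)-|w-z_j|^2\big\}.
\end{equation}
Let $\varrho$ be the distance to $\{x,x'\}$. We have $|\phi|\leq C\log L$ and $|\na\phi|\leq C\min(1/(1+\varrho),L/\varrho^2)$. For $|t|\leq L$, only $|w-z_j|\leq C_0L$ matters in \eqref{eq:dual}, for some constant $C_0$. For such $w$, the quotient $|\phi(w)-\phi(z_j)|/|w-z_j|$ is at most $C\log L/(1+\varrho(z_j))$. It is at most $CL/\varrho(z_j)^2$ if $\varrho(z_j)\geq2C_0L$. By \eqref{eq:n2}, the right-hand side of \eqref{eq:dual} is thus at most $Ct^2\log^3L$.

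Taking $t=\pm\sqrt L$ gives $\mu(|X-\dE X|\geq L^{0.6}/2)\leq\e^{-L^{1.1}/4}$. Since $\tilde u$ is $CN$-Lipschitz, a union bound over a net shows that, with probability at least $1-N^{-2}$,
\begin{equation}\label{eq:fluct}
|\tilde u(x)-\tilde u(x')|\leq L^{0.6}\quad\text{for all }x,x'\in B(0,2N)\text{ with }|x-x'|\leq L .
\end{equation}

\emph{Step 2: the mean potential.} The function $u_0$ is radial, and $\psi(r):=u_0'(r)/2$ solves
\begin{equation}\label{eq:ode}
(r\psi)'=2r(1-\rho_0),\qquad\psi(0)=0 .
\end{equation}
Hence $r-M/r\leq\psi\leq r$ and $|\na^2u_0|\leq C$. By \eqref{eq:PIsym} and \eqref{eq:n2}, $F(x)$ and its first two derivatives have variance at most $C$. The Sobolev inequality gives $\dE\sup_{B(x,2)}|F-\dE F|^2\leq C$, and so $\dE F^\sharp(x)^2\leq C$. An integration by parts gives $\dE\sum_i\kappa(z_i-x)F_i=\dE\sum_i\pd\kappa(z_i-x)=O(1)$. Taking expectations in \eqref{eq:ward}, we obtain $\rho_0|\psi|\leq C_1$ for some constant $C_1$.

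By \eqref{eq:ode}, it follows that $\psi'\geq1/2$ wherever $|\psi|\geq4C_1$. So there is $r_*\leq\sqrt M+4C_1$ such that
\[
|\psi|\leq4C_1\text{ on }[0,r_*],\qquad\psi\geq4C_1\text{ and }\psi'\geq1/2\text{ on }[r_*,\infty).
\]
In particular $u_0$ is the sum of a convex function and a $C$-Lipschitz function. We set $\Sigma_1:=B(0,r_*+L^{0.7})$.

\emph{Step 3: confinement.} We use isotropic averaging, as in \cite{Tho}. For $v\in\dC$, let $z'$ be $z$ with $z_i$ replaced by $z_i+v$. Then $\dE\,\e^{U(z)-U(z')}=1$. Convolve this identity in $v$ with $\kappa$. By Jensen's inequality and $\ell\geq0$,
\[
\dE\,\e^{u(z_i)-u(z_i+v)}\leq C(1+|v|)^2 .
\]
Thus, with probability at least $1-N^{-2}$, we have $u(z_i)-u(z_i+v)\leq4L$ for all $i$ and for the four vectors $v=\ii^kL^{0.7}/4$. Moreover $\sum|z_i|^2$ has the Gamma law of shape $N+aN(N-1)/2$, so $r_{\max}\leq N$ with probability at least $1-N^{-2}$. Let $\cG$ be the event that these two properties and \eqref{eq:fluct} hold.

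If $z_i\notin\Sigma_1$, Step 2 gives $u_0(z_i)-u_0(z_i+v)\geq cL^{1.4}$ for one of the four vectors. This is impossible on $\cG$. At $r=r_*+L^{0.7}+1$, equation \eqref{eq:ode} then gives $r^2\geq\pi^{-1}\int_{B(0,r)}\rho_0\geq M-1$. Hence $\Sigma_1\supset\Sigma_0$.

\emph{Step 4: counts.} Let $\phi$ be a standard bump function on a disc of radius $l\in[1,L/2]$ contained in $B(0,2N)$. By \eqref{eq:fluct}, on $\cG$,
\[
\Big|\int\phi\,(\rho-\rho_0)\Big|=\frac14\Big|\int\tilde u\,\Delta\phi\Big|\leq CL^{0.6}.
\]
With $l$ constant this completes (i). If the disc lies in $B(0,r_*)$, then also $|\int\phi(1-\rho_0)|\leq Cl$. For $l=L^{0.7}$ we get $\int\phi\rho>0$, which gives (ii).

\emph{Step 5: barriers.} Let $|z_i-z_j|\leq10L^{0.7}$. By (i), the disc $B(m,20L^{0.7})$ contains at most $CL^2$ particles. By \eqref{eq:angle}, for at least half of the $\lambda\in[1/L,2/L]$, we have $s_k(\lambda)\geq L^{-4}$ for all of them other than $i,j$. Fix such a $\lambda$. The mutual interaction of $i$ and $j$ increases by at most $C\log L$ along the path. The remaining potential felt by each of them is
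\[
u_0(x)+\tilde u(x)+2a\sum_{k\in\{i,j\}}\log_\kappa(x-z_k)+2a\sum_{k\neq i,j}\ell(x-z_k).
\]
We bound the increase of each term, summed over the two moving particles.

For $u_0$, replacing $w_\pm$ by $m\pm th$ costs $CL^{0.7}$. Indeed $\lambda|h|\leq1$, and $|\na u_0|\leq CL^{0.7}$ within distance $1$ of $\Sigma_1$. After this replacement the convex part of $u_0$ does not increase, and the Lipschitz part contributes $CL^{0.7}$. The second term contributes $2L^{0.6}$ by \eqref{eq:fluct}, and the third $C\log L$. In the last sum, only the at most $CL^{0.6}$ particles within distance $1$ of $w_+$ or $w_-$ can contribute positively. By \eqref{eq:minmax}, each contributes at most $C\log L$. The barrier is thus at most $CL^{0.7}$, and (iii) follows.
\end{proof}

\subsection{Entropy of the labels}

Fix $f\in\cF$. For a given $z$, view $\sigma\in\mathfrak S_N$ as a uniformly random labelling of the points $z_1,\ldots,z_N$. Let $f_*(z)^2$, $V(z)^2$ and $\cS(z)$ be, respectively, the mean of $f(\sigma z)^2$, the variance of $f(\sigma z)$, and the entropy of $f(\sigma z)^2$. Then
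\begin{equation}\label{eq:decomp}
\Ent(f^2)=\Ent(f_*^2)+\dE\cS .
\end{equation}
Let $\delta_{ij}(z)^2$ be the mean of $(f(\sigma\tau_{ij}z)-f(\sigma z))^2$. For a set $B$ of particles, define
\[
G_B^2:=\frac1{|B|}\sum_{i,j\in B}\delta_{ij}^2,\qquad G^2:=\frac1N\sum_{i,j}\delta_{ij}^2,\qquad\cD:=\sum_{i<j}\e^{-6b_{ij}}\delta_{ij}^2,
\]
with $G_\emptyset:=0$. The functions $f_*,V,G$ are symmetric. They are seminorms of the vector $(f(\sigma z))_\sigma$, with $V\leq f_*$ and $G\leq2\sqrt Nf_*$. Using also Lemma \ref{le:exch} for each $f\circ\sigma$, we get
\begin{equation}\label{eq:grad}
\cI(f_*)\leq\cI(f),\quad\cI(V)\leq\cI(f),\quad\cI(G)\leq4N\cI(f),\quad\dE\cD\leq C\cI(f).
\end{equation}
Clearly $\delta_{ij}\leq2V$. The transposition of the two ends of a simple path is a product of the transpositions along it, each used at most twice. As in the comparison method of \cite{DSC}, this gives for any sequence of particles
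\begin{equation}\label{eq:chain}
\delta_{i_0i_k}\leq2(\delta_{i_0i_1}+\cdots+\delta_{i_{k-1}i_k}).
\end{equation}

We need three classical inequalities. For a function $g$ on $\mathfrak S_p$, or on the $k$-subsets of a $p$-set with $0<k<p$, let $\mathcal Q(g)$ be the uniform mean of $p^{-1}\sum_\tau(g\circ\tau-g)^2$. The sum is over all transpositions. On $\mathfrak S_p$, the variance of $g$ is at most $C\mathcal Q(g)$ by \cite{DS}, and the entropy of $g^2$ is at most $C\log p\,\mathcal Q(g)$ by \cite{LY}. On $k$-subsets, the entropy of $g^2$ is at most $C\log\frac{p^2}{k(p-k)}\,\mathcal Q(g)$ by \cite[Th.~5]{LY}. The constants are universal.

Let $\cS_B$ be the mean conditional entropy of $f(\sigma z)^2$ given the labels of the points outside $B$. The first two inequalities give
\begin{equation}\label{eq:RT}
V^2\leq CG^2,\qquad\cS_B\leq CL\,G_B^2 .
\end{equation}
If $B$ is the disjoint union of nonempty sets $B'$ and $B''$, the third gives
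\begin{equation}\label{eq:BL}
\cS_B\leq\cS_{B'}+\cS_{B''}+C\log\Big(\frac{|B|^2}{|B'||B''|}\Big)\frac1{|B|}\sum_{i\in B',\,j\in B''}\delta_{ij}^2 .
\end{equation}
To see this, condition further on the set of labels carried by $B'$. By tensorization, the mean conditional entropy is at most $\cS_{B'}+\cS_{B''}$. For the rest, apply the inequality on subsets to the conditional $L^2$ norm of $f$. Its increments are bounded by Minkowski's inequality, since exchanging two labels is a bijection between the corresponding fibers.

\medskip

For a site $y$, let $\pi(y)$ be the index of the nearest particle, and let $k_y$ be the number of particles in the cell of $y$. Set
\[
w_y:=(1+|y-z_{\pi(y)}|)^3\max_i\e^{6b_{i\pi(y)}},
\]
where $i$ runs over the particles of that cell and over the $\pi(y')$ with $y'\sim y$. Call $y$ \emph{bad} if $w_y>N^{0.2}$. Let $\hat w_y:=\min(w_y,N^{0.2})$ and $T:=\sum_y(\hat w_y^4+k_y^4)\geq N/4$. Define
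\[
\cR:=\cA\cap\{\cE\leq N^{1.01}\}\cap\{T\leq N^{1.01}\}\cap\{\text{at most $N^{0.2}$ sites are bad}\}.
\]

\begin{lemma}[Regular configurations]\label{le:regular}
We have $\IND_\cA T\preceq N$ and $\IND_{\cR^c}\preceq N^{-0.01}$. On $\cG$ no site is bad.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:regular}]
By Lemma \ref{le:barrier}, there is $C_2\geq1$ such that $w_y\leq\e^{C_2r^2}$ whenever $r\geq C_2$ and $B(y,r)$ is screened. Apply Proposition \ref{pr:screen} with $A=100C_2$, taking for $r_0$ a power of two larger than $C_2$. Consider for each site its smallest screened dyadic radius in $[r_0,r_1]$, if there is one. Summing over dyadic $r\in[r_0,r_1]$, we get
\[
\sum_y\hat w_y^4\leq CN+\sum_r\min\big(\e^{16C_2r^2},N^{0.8}\big)\mathcal N_r\preceq N+N^{0.95}L .
\]
Also $\IND_\cA\sum k_y^4\preceq N$ by Lemma \ref{le:apriori}. This proves the first claim.

Let $r$ be the largest power of two with $C_2r^2\leq0.2L$. The number of bad sites is at most $\mathcal N_r$, and $\mathcal N_r\preceq N^{0.15}$. Moreover $\IND_{\cA^c}\leq J\IND_{\cA^c}/N\preceq1/N$ and $\cE\preceq N$. The second claim follows. The third follows from (ii) and (iii) of Proposition \ref{pr:typical}.
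\end{proof}

We identify a block with the set of its particles. Let $B_0$ be the set of particles outside $\Sigma_0$, and put
\[
G_0^2:=\frac1N\sum_{i\in B_0}\sum_{j=1}^N\delta_{ij}^2,\qquad\cD_*:=\cD+\IND_{\cG^c}V^2 .
\]

\begin{lemma}[From local to global exchanges]\label{le:paths}
On $\cR$, every block of side $l\geq N^{0.3}$ contains $\asymp l^2$ particles. Moreover, for such $l$,
\[
\sum_{B\text{ of side }l}G_B^2\leq C\min\Big(\sqrt T\,l\,\cD_*,\ \frac N{l^2}G^2\Big),
\qquad\text{and}\qquad G_0^2\leq CN^{0.99}\cD_* .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:paths}]
For a Lipschitz function $\phi$ with compact support, $|\int\phi(\rho-\IND_\Sigma)|\leq\|\na\phi\|_2\sqrt\cE$. Bump functions give the counts in the blocks, and hence the bound by $NG^2/l^2$. A radial cutoff with a transition of width $N^{0.46}$ gives $|B_0|\leq CN^{0.96}$.

Let $y_i$ be the site whose cell contains $z_i\in\Sigma_0$, and let $\Delta_y:=\sum_{y'\sim y}\delta_{\pi(y)\pi(y')}$. For each $j$ we have $\sum_y(1+|y-z_j|)^{-3}\leq C$. We use this at the good sites, and $\delta_{ij}\leq2V$ and $k_y\leq T^{1/4}$ at the bad ones. This gives
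\begin{equation}\label{eq:sites}
\sum_y\frac{\Delta_y^2}{\hat w_y}\leq C\cD_*,\qquad\sum_{i\notin B_0}\delta_{i\pi(y_i)}^2\leq C\sqrt N\,\cD_* .
\end{equation}
Join any two sites $y,y'$ of a block $B$ by a lattice path in $B$ which follows the segment in the reference square. Given $y$, at most $Cl^2/(1+|x-y|)$ of these paths visit the site $x$. By \eqref{eq:chain},
\[
\frac1{l^2}\sum_{y'}\delta_{\pi(y)\pi(y')}\leq CP(y),\qquad P(y):=\sum_{x}\frac{\Delta_x}{1+|x-y|},
\]
where $x,y,y'$ run over the sites of $B$. Now join $i$ to $j$ through $\pi(y_i)$, $\pi(y')$ and $\pi(y_j)$, and average over $y'$. We get
\[
G_B^2\leq C\sum_{i\in B}\delta_{i\pi(y_i)}^2+C\sum_yk_yP(y)^2 .
\]
By Hölder's inequality, $\sum_x(\hat w_x+k_x)/(1+|x-y|)\leq CT^{1/4}\sqrt l$ for every $y$. The Cauchy\,--\,Schwarz inequality then yields
\[
\sum_yk_yP(y)^2\leq CT^{1/4}\sqrt l\sum_{x,y}\frac{k_y}{1+|x-y|}\frac{\Delta_x^2}{\hat w_x}\leq C\sqrt T\,l\sum_x\frac{\Delta_x^2}{\hat w_x}.
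\]
Summing over the blocks and using \eqref{eq:sites} gives the bound by $\sqrt T\,l\,\cD_*$.

Outside $\cG$, we simply use $G_0^2\leq4|B_0|V^2$. On $\cG$, take points at spacing at most $1$ on the segment $[z_i,z_j]\subset\Sigma_1$, replace each by its nearest particle, and erase loops. By Proposition \ref{pr:typical}, \eqref{eq:chain} and the Cauchy\,--\,Schwarz inequality,
\[
\delta_{ij}^2\leq N^{1/2+o(1)}\sum_{k:\ \mathrm{dist}(z_k,[z_i,z_j])\leq4L^{0.7}}\ \sum_{k'}\e^{-6b_{kk'}}\delta_{kk'}^2 .
\]
Since $n\leq CL^{0.6}$, for given $i$ and $k$ at most $N^{1+o(1)}/(1+|z_i-z_k|)$ indices $j$ satisfy this distance condition. For the same reason,
\[
\sum_{i\in B_0}\frac1{1+|z_i-z_k|}\leq N^{o(1)}|B_0|^{1/2}\leq N^{0.48+o(1)}.
\]
Hence $G_0^2\leq N^{0.98+o(1)}\cD$ on $\cG\cap\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:LSI}]
We first bound $\dE G^2$. By Lemma \ref{le:regular} and Proposition \ref{pr:typical}, the event $\Omega:=\cR\cap\cG\cap\{T\leq C_3N\}$ has probability at least $1/2$ if $C_3$ is large. On $\Omega$, Lemma \ref{le:paths} applied to the largest block $\Sigma_0$ gives
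\[
G^2\leq G_{\Sigma_0}^2+2G_0^2\leq CN\cD .
\]
Since $G$ is symmetric, \eqref{eq:PIsym} and \eqref{eq:grad} give
\begin{equation}\label{eq:G}
\dE G^2\leq C\,\dE(\IND_\Omega G^2)+C\,\Var(G)\leq CN\cI(f),
\quad\text{hence}\quad\|G\|_\cH^2\leq CN\cI(f).
\end{equation}
By \eqref{eq:RT}, $\dE V^2\leq CN\cI(f)$. Using \eqref{eq:PIsym} for $V$, we deduce
\begin{equation}\label{eq:Dstar}
\dE\cD_*\leq\dE\cD+2\Var(V)+2\mu(\cG^c)\,\dE V^2\leq C\cI(f).
\end{equation}

We now bound $\cS$ on $\cR$. Use \eqref{eq:BL} to separate $B_0$ from the bulk. Then split the bulk dyadically down to the side $l_0\in[N^{0.3},2N^{0.3})$, with three applications of \eqref{eq:BL} for each block. By Lemma \ref{le:paths}, these splittings have parts of comparable sizes, so their logarithmic factors are bounded. Finally apply \eqref{eq:RT} to $B_0$ and to the blocks of side $l_0$. Averaging \eqref{eq:chain} over an intermediate particle gives $G_{B_0}^2\leq16G_0^2$. We obtain
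\[
\cS\leq CL\Big(G_0^2+\sum_{B\text{ of side }l_0}G_B^2\Big)+C\sum_{l>l_0}\ \sum_{B\text{ of side }l}G_B^2 .
\]
By Lemma \ref{le:paths}, the first term is at most $CN\cD_*$. In the second, use the bound $\sqrt T\,l\,\cD_*$ for $l\leq N/\sqrt T$, and the bound $NG^2/l^2$ for larger $l$. Both sums are geometric, so $\cS\leq CN\cD_*+CTG^2/N$ on $\cR$. Outside $\cR$, we have $\cS\leq CLG^2$ by \eqref{eq:RT}. Thus, everywhere,
\[
\cS\leq CN\cD_*+C\Theta G^2,\qquad\Theta:=\IND_\cR\frac TN+L\,\IND_{\cR^c}.
\]
Lemma \ref{le:regular} gives $\Theta\preceq1$. We apply this to the test function $G\in\cH$ and use \eqref{eq:G} and \eqref{eq:Dstar}:
\[
\dE\cS\leq CN\,\dE\cD_*+C\|G\|_\cH^2\leq CN\cI(f).
\]

For the finitely many $N<N_0(a)$, this last bound also holds. Indeed $\cS\leq CV^2$ by \eqref{eq:RT}, and $\dE V^2\leq\Var(f)\leq C\cI(f)$ by \cite[Th.~1.3]{BCF}. For all $N\geq2$, Section \ref{se:sym} and \eqref{eq:grad} give $\Ent(f_*^2)\leq CN\cI(f)$. By \eqref{eq:decomp}, this proves \eqref{eq:goal}. That inequality extends to $\cH$ by density, and its linearization at $f=1$ is the Poincaré inequality.
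\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BM} S. Becker and A. Menegaki, \emph{Spectral gaps for mean-field Coulomb gases}, arXiv:2608.21215.

\bibitem{Ber} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. 312 (1998), 785--792.

\bibitem{BCF} F. Bolley, D. Chafaï and J. Fontbona, \emph{Dynamics of a planar Coulomb gas}, Ann. Appl. Probab. 28 (2018), 3152--3183.

\bibitem{BL} J. Boursier and T. Leblé, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.

\bibitem{Caf} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{Cha} D. Chafaï, \emph{An optimal Poincaré inequality for the complex Ginibre log-gas}, arXiv:2608.19358.

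\bibitem{CE} D. Cordero-Erausquin, \emph{On Berndtsson's generalization of Prékopa's theorem}, Math. Z. 249 (2005), 401--410.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. 21 (1993), 2131--2156.

\bibitem{DS} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete 57 (1981), 159--179.

\bibitem{Goz} N. Gozlan, \emph{A characterization of dimension free concentration in terms of transportation inequalities}, Ann. Probab. 37 (2009), 2480--2498.

\bibitem{GLNW} A. Guillin, W. Liu, B. Nectoux and L. Wu, \emph{From one particle to $N$ particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus}, arXiv:2610.35350.

\bibitem{Hor} L. Hörmander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. 113 (1965), 89--152.

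\bibitem{LW} A. Laptev and T. Weidl, \emph{Hardy inequalities for magnetic Dirichlet forms}, Oper. Theory Adv. Appl. 108, Birkhäuser, 1999, 299--305.

\bibitem{LY} T.-Y. Lee and H.-T. Yau, \emph{Logarithmic Sobolev inequality for some models of random walks}, Ann. Probab. 26 (1998), 1855--1873.

\bibitem{Osa} H. Osada, \emph{Ginibre interacting Brownian motion in infinite dimensions is sub-diffusive}, arXiv:2109.14833.

\bibitem{Ros} M. Rosenzweig, \emph{Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale}, arXiv:2608.24863.

\bibitem{Ser} S. Serfaty, \emph{Lectures on Coulomb and Riesz gases}, arXiv:2407.21194.

\bibitem{Suz} K. Suzuki, \emph{Spectral gap for unlabelled Ginibre interacting Brownian motion}, arXiv:2608.17437.

\bibitem{Tho} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb gas}, Comm. Pure Appl. Math. 77 (2024).

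\end{thebibliography}

\end{document}
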